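# On Higher-Order Smoothness of Banach Spaces and the UMD Property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every UMD space has an equivalent uniformly smooth norm. In 1975, Pisier showed that the converse fails. We determine how much more smoothness restores it. A Banach space with a $C^\infty$ bump function is UMD unless it contains $c_0$; such spaces were previously known to be superreflexive. At finite order, a $C^k$ bump and cotype $q$ together force the UMD property if and only if $q\le k$. For norms whose $m$-th power is a polynomial, we bound the UMD constant by $12\,m\log m$, which is optimal up to the logarithm. This covers the Gowers norms and all graph norms. The positive results come from restricting a polynomial to a plane.

## 1. Introduction and Main Results

Let $X$ be a real Banach space. We are concerned with three properties that $X$ may have. It is *superreflexive* if it has an equivalent uniformly smooth norm. It is *$C^k$-smooth*, where $k\in\mathbb N\cup\{\infty\}$, if it carries a $C^k$ bump, i.e., a nonzero real function of Fréchet class $C^k$ with bounded support. It is *UMD* if for some (equivalently, every) $1<r<\infty$ there is a constant $\beta$ such that
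$$\mathbb E\Big\|\sum_{j=1}^n\varepsilon_jd_j\Big\|^r\le\beta^r\,\mathbb E\Big\|\sum_{j=1}^nd_j\Big\|^r\tag{1.1}$$
for all $X$-valued martingale difference sequences $(d_j)$ and all signs $\varepsilon_j=\pm1$. The UMD spaces are the ones to which the classical theory of singular integrals extends [15].

UMD spaces are superreflexive. Pisier [20] constructed a superreflexive space that is not UMD, and Bourgain [3] and Qiu [21] found Banach lattices of this kind. First-order smoothness, even when uniform, therefore does not imply (1.1).

Higher-order smoothness is much more restrictive, once one sets aside $c_0$, which is $C^\infty$-smooth. Fabian, Whitfield and Zizler [10] proved that a $C^2$-smooth space not containing $c_0$ is superreflexive and has type 2. Deville [5, 6] proved that a $C^\infty$-smooth space not containing $c_0$ carries a polynomial that separates the origin from the unit sphere. The basic examples are the spaces in which $\|x\|^m$ is itself a polynomial. Reznick [23] showed that these are uniformly convex and uniformly smooth. See [7, 8, 12] for further results.

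These theorems leave open whether any amount of smoothness implies the UMD property. We know of no formal conjecture on this point, but to our knowledge the answer was unknown even when $\|x\|^4$ is a polynomial. Our two main results settle the question.

**Theorem 1.1.** *A $C^\infty$-smooth Banach space is UMD if and only if it has no subspace isomorphic to $c_0$.*

**Theorem 1.2.** *Let $k\ge2$ be an integer and let $2\le q<\infty$.*

1. *If $q\le k$, then every $C^k$-smooth Banach space of cotype $q$ is UMD.*
2. *If $q>k$, then there is a separable Banach lattice of cotype $q$ that is not UMD and whose norm is of class $C^k$ away from the origin.*

For $k=q=2$, the first assertion follows from [10] and Kwapień's theorem [17], since the space is then isomorphic to a Hilbert space. One might hope to treat larger $k$ in the same way, by embedding the space into a Lebesgue space. This already fails for the Schatten class $S^4$, whose norm is the fourth root of a polynomial but which does not embed into $L^4$ [19].

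We use instead that (1.1) compares just two vectors $f$ and $g$ of $L^r(X)$. If $p$ is a homogeneous polynomial on $X$, then
$$t\longmapsto\mathbb E\,p(g+tf)$$
is a polynomial in one variable. The triangle inequality controls its real values, and these control its complex values, independently of the dimension of $X$. In Section 3 we exploit this twice. We bound the Hilbert transform when $p$ is comparable to a power of the norm, and we construct a polynomial Burkholder function when $p$ equals a power of the norm.

Section 4 recalls how a smooth bump produces such a polynomial. Section 5 constructs the lattice in Theorem 1.2, and Section 6 assembles the proofs. Section 7 gives applications.

## 2. Background and Notation

All spaces are real and nonzero, and $\log$ is the natural logarithm. We write $\|f\|_r=(\mathbb E\|f\|^r)^{1/r}$ for an $X$-valued function on a probability space.

### 2.1. Forms and separating polynomials

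A *form* of degree $m$ on $X$ is a function $p(x)=T(x,\dots,x)$, where $T$ is a bounded symmetric $m$-linear form. It extends to $X+iX$ by complex multilinearity. A *polynomial* is a finite sum of forms and a constant. The norm of $X$ is a *polynomial norm of degree $m$* if $\|x\|^m$ is a form of degree $m$. This form is then convex, and $m$ is even.

A polynomial $P$ is *separating* if $P(0)=0$ and $\inf_{\|x\|=1}|P(x)|>0$. Write such a polynomial as $P_1+\dots+P_k$, with $P_j$ a form of degree $j$, and let $m=4\cdot k!$. The form $\sum_jP_j^{m/j}$ is bounded below by a positive constant on the unit sphere. After rescaling, we obtain a form $p$ of even degree $m\ge4$ and a constant $\kappa\ge1$ such that
$$\kappa^{-1}\|x\|^m\le p(x)\le\|x\|^m\qquad\forall x\in X.\tag{2.1}$$

### 2.2. Martingale transforms and the Hilbert transform

Let $\beta_r(X)$ be the least constant in (1.1). It is unchanged if only finite probability spaces are allowed [15, Chapter 4]. Burkholder [4] proved that $\beta_r(\mathbb R)=r-1$ for $r\ge2$, so $\beta_r(X)\ge r-1$ for every $X$.

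The *Hilbert transform* of an $X$-valued trigonometric polynomial of mean zero is defined by
$$u(\theta)=\sum_{j=1}^N(a_j\cos j\theta+b_j\sin j\theta),\qquad Hu(\theta)=\sum_{j=1}^N(a_j\sin j\theta-b_j\cos j\theta).$$
The circle carries normalized Lebesgue measure.

### 2.3. Cotype and quoted results

The space $X$ has *cotype $q$* if there is a constant $C$ such that $\sum\|x_j\|^q\le C\,\mathbb E\|\sum\epsilon_jx_j\|^q$ for all finite sequences $(x_j)$, where the $\epsilon_j$ are independent uniform signs. Cotype $q$ implies every larger cotype and excludes subspaces isomorphic to $c_0$. Superreflexive spaces have finite cotype.

We use the following results.

* **(F1)** (Bourgain [3].) Suppose that for some $1<r<\infty$ and some $C$, one has $\|Hu\|_r\le C\|u\|_r$ for all $u$ as above. Then $X$ is UMD.
* **(F2)** (Fabian, Whitfield and Zizler [10]; see [7, Section V.3].) A $C^2$-smooth space not containing $c_0$ is superreflexive.
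* **(F3)** (Bessaga and Pełczyński [2].) In a space not containing $c_0$, a series whose finite subsums are uniformly bounded converges unconditionally.
* **(F4)** (Qiu [21].) Let $1<a<q<\infty$, and put $E_0=\mathbb R$ and $E_{n+1}=\ell_a^2(\ell_q^2(E_n))$. There is a constant $c>1$ such that $\beta_2(E_n)\ge c^n$ for all $n$.

## 3. Hilbert Transform and Martingale Inequalities for Forms

The first result of this section requires no convexity of the form.

**Theorem 3.1.** *Suppose that $X$ carries a form of even degree $m\ge4$ satisfying (2.1). Then*
$$\|Hu\|_m\le4e\,\kappa\,m\log m\;\|u\|_m$$
*for every $X$-valued trigonometric polynomial $u$ of mean zero. In particular, every Banach space with a separating polynomial is UMD.*

In general the UMD constant is bounded only by the square of the norm of the Hilbert transform, up to a constant factor, and Lorist and van Neerven [18] have shown that the square is needed. For polynomial norms, convexity lets us avoid this loss.

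**Theorem 3.2.** *If $X$ has a polynomial norm of degree $m\ge4$, then*
$$m-1\le\beta_m(X)\le12\,m\log m.$$
*For $m=4$ one has $3\le\beta_4(X)\le\sqrt2+\sqrt3<3.15$.*

Both proofs rest on the next lemma. Estimates of this kind, with the same factor $m\log m$, are due to Harris [13]. Appendix A contains a proof with the constants that we need. Throughout this section,
$$\rho:=\frac1{4m\log m}.$$

**Lemma 3.3.** *Let $m\ge4$, and let $G$ be a univariate polynomial with $|G(t)|\le(1+|t|)^m$ for all real $t$. Then $|G(z)|\le e$ for all complex $z$ with $|z|\le\rho$.*

### 3.1. Proof of Theorem 3.1

We start from the identity that M. Riesz [24] used for scalar functions and even exponents. Let $u\neq0$ and $v=Hu$. Normalize so that $\|v\|_m=1$, and put $\eta=\|u\|_m$. The function
$$v-iu=-i\sum_{j=1}^N(a_j-ib_j)e^{ij\theta}$$
has only positive frequencies. By multilinearity so does $p(v-iu)$, and hence $\mathbb E\,p(v-iu)=0$.

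Consider the polynomial
$$G(z):=\mathbb E\,p(v+zu/\eta).$$
We have just seen that $G(-i\eta)=0$. By (2.1) and the triangle inequality in $L^m(X)$,
$$G(0)\ge\kappa^{-1}\qquad\text{and}\qquad0\le G(t)\le(1+|t|)^m\quad\forall t\in\mathbb R.$$

Suppose that $\eta<\rho$. By Lemma 3.3, the function $z\mapsto G(\rho z)/e$ is bounded by 1 on the unit disk, and it vanishes at $-i\eta/\rho$. The Schwarz–Pick lemma gives $G(0)/e\le\eta/\rho$. Therefore
$$\eta\ge\frac{\rho}{e\kappa}.$$
This also holds when $\eta\ge\rho$, and it is the asserted inequality. The last statement of the theorem follows from Section 2.1 and (F1). ∎

### 3.2. Proof of Theorem 3.2

The lower bounds were recalled in Section 2.2. For the upper bounds we follow Burkholder's method [4]. Call $U:X\times X\to\mathbb R$ a *Burkholder function* if, for both signs $\varepsilon$ and all $x,y\in X$,
$$U(x,\varepsilon x)\le0\qquad\text{and}\qquad h\mapsto U(x+h,y+\varepsilon h)\text{ is concave}.\tag{3.1}$$

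Let $f=\sum d_j$ and $g=\sum\varepsilon_jd_j$ be as in (1.1), on a finite probability space. By conditional Jensen's inequality, deleting the last difference from both sums does not decrease $\mathbb E\,U(f,g)$ as long as $n\ge2$. Thus every Burkholder function satisfies
$$\mathbb E\,U(f,g)\le\mathbb E\,U(d_1,\varepsilon_1d_1)\le0.\tag{3.2}$$

Write $p(x)=\|x\|^m$. We will take $U(x,y)$ to be a linear functional of the restriction of $p$ to the plane spanned by $x$ and $y$.

#### 3.2.1. General degree

The functional comes from a quadrature formula for odd polynomials.

**Lemma 3.4.** *Let $\delta=\rho/3$ and $w(t)=(1+\delta|t|)^m$. There is a positive Borel measure $\sigma$ on $\mathbb R$ such that*
$$\int w\,d\sigma\le\frac e3\qquad\text{and}\qquad\int\varphi\,d\sigma=\varphi(1)$$
*for every odd real polynomial $\varphi$ of degree less than $m$.*

*Proof.* Let $\varphi$ be such a polynomial with $|\varphi|\le w$ on $\mathbb R$. Then $G(z)=\varphi(z/\delta)$ satisfies the hypothesis of Lemma 3.3 and vanishes at 0. By the Schwarz lemma,
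$$|\varphi(1)|=|G(\delta)|\le e\delta/\rho=e/3.$$

The map $\varphi/w\mapsto\varphi(1)$ is therefore a linear functional of norm at most $e/3$ on a subspace of $C_0(\mathbb R)$. By the Hahn–Banach and Riesz theorems, it is integration against a signed measure $\nu=\nu_+-\nu_-$ of total variation at most $e/3$.

Let $\check\nu_-$ be the image of $\nu_-$ under $t\mapsto-t$. Since $\varphi/w$ is odd, the measure $\sigma=w^{-1}(\nu_++\check\nu_-)$ has both required properties. ∎

Define
$$U(x,y):=p(y+x)-\int p(y+tx)\,d\sigma(t).$$
The integral converges because $w$ is $\sigma$-integrable. The odd part of $t\mapsto p(y+tx)$ has degree less than $m$, so by Lemma 3.4 it contributes nothing to $U$. Hence
$$U(-x,y)=U(x,y).\tag{3.3}$$

We check (3.1), first for $\varepsilon=-1$. We have $U(x,-x)=-\int p((t-1)x)\,d\sigma(t)\le0$. Moreover,
$$U(x+h,y-h)=p(y+x)-\int p\big(y+tx+(t-1)h\big)\,d\sigma(t).$$
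This is concave in $h$, because $p$ is convex and $\sigma$ is positive.

The case $\varepsilon=1$ reduces to the previous one, since (3.3) gives $U(x,x)=U(-x,x)$ and $U(x+h,y+h)=U(-x-h,y+h)$.

Inequality (3.2) now reads
$$\|g+f\|_m^m\le\int\|g+tf\|_m^m\,d\sigma(t).$$
Suppose that $\|g\|_m=1$ and $\|f\|_m\le\delta$. The right-hand side is then at most $\int w\,d\sigma\le e/3$. The left-hand side is at least
$$(1-\delta)^m\ge1-m\delta=1-\frac1{12\log m}>\frac{11}{12}>\frac e3.$$
This contradiction proves that $\beta_m(X)\le1/\delta=12\,m\log m$.

#### 3.2.2. Degree four

Let $T$ be the symmetric 4-linear form of $p$, and put $Q(x,y)=T(x,x,y,y)$. We use the generalized Cauchy–Schwarz inequality of El Khadir [9]: every convex quartic form satisfies
$$Q(x,y)\le\sqrt{p(x)p(y)}.\tag{3.4}$$
It involves only the span of $x$ and $y$, so it is valid in $X$.

Let $z=(\sqrt2+\sqrt3)^2$, which satisfies $z^2-10z+1=0$. Set
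$$\lambda=\frac z{z-2},\qquad\mu=\frac{z(2z-1)}{z-2},\qquad U(x,y)=p(y)-6\lambda Q(x,y)-\mu\,p(x).$$
Direct substitution gives
$$(\lambda-1)(\lambda+\mu)=4\lambda^2\qquad\text{and}\qquad z^2-6\lambda z-\mu=0.$$

Clearly $U(x,\pm x)\le0$. For fixed $h$, the bilinear form $B=T(\cdot,\cdot,h,h)$ is positive semidefinite, because $12B(x,x)=D^2p(x)[h,h]$. The second derivative of $t\mapsto U(x+th,y+\varepsilon th)$ at $t=0$ equals
$$-12\big[(\lambda-1)B(y,y)+4\varepsilon\lambda B(x,y)+(\lambda+\mu)B(x,x)\big]=-12B(\xi,\xi)\le0,$$
where $\xi=\sqrt{\lambda-1}\,y+\varepsilon\sqrt{\lambda+\mu}\,x$. So $U$ is a Burkholder function.

Let $f\ne0$. By (3.2), (3.4) and the usual Cauchy–Schwarz inequality, the ratio $r=\|g\|_4^2/\|f\|_4^2$ satisfies $r^2-6\lambda r-\mu\le0$. The only positive root of this quadratic is $z$, so $r\le z$. ∎

**Open problem.** We do not know whether the logarithm in Theorem 3.2 can be removed. It is absent for $L^m$ [4] and for the Schatten class $S^m$ [22].

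## 4. From Smooth Bumps to Separating Polynomials

The link between smoothness and polynomials is due to Deville [5, 6], whose argument develops one of Kurzweil [16]. We include a proof of the version that we use, since the exact relation between smoothness and cotype matters in Theorem 1.2.

**Theorem 4.1** (Deville). *Let $k\ge2$ be an integer. A $C^k$-smooth Banach space of cotype $k$ has a separating polynomial.*

*Proof.* Suppose that $X$ has no separating polynomial. Let $C$ be a constant for the cotype $k$ inequality, and put $\eta=2^{-k-2}/C$. Choose a $C^k$ bump $b$ with $b(0)=1$ and $b(x)=0$ for $\|x\|\ge1$. Write
$$P_x(h)=\sum_{j=1}^k\frac1{j!}D^jb(x)[h^j].$$
Call $r\in\{1,\frac12,\frac14,\dots\}$ *admissible* for a set $K$ if
$$|b(x+h)-b(x)-P_x(h)|\le\eta r^k\qquad\text{whenever }x\in K\text{ and }\|h\|=r.$$
By Taylor's formula and the continuity of $D^kb$, every compact set has an admissible number.

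We construct finite sets $K_n$, starting from $K_0=\{0\}$. Let $r_n$ be the largest admissible number for $K_{n-1}$. The polynomial
$$h\longmapsto\sum_{x\in K_{n-1}}\big(P_x(r_nh)^2+P_x(-r_nh)^2\big)$$
vanishes at 0 and is not separating. So there is a vector $h_n$ of norm $r_n$ such that $|P_x(\pm h_n)|\le\eta r_n^k$ for all $x\in K_{n-1}$. Put $K_n=K_{n-1}+\{-h_n,0,h_n\}$. By induction,
$$|b-1|\le2\eta\sum_{j\le n}r_j^k\qquad\text{on }K_n.$$

We claim that every $K_n$ lies in the unit ball. If $K_{n-1}$ does, then $K_n$ lies in the ball of radius 2, and cotype gives $\sum_{j\le n}r_j^k\le2^kC$. Hence $b\ge\frac12$ on $K_n$, which proves the claim. The same estimate shows that $r_n\to0$.

By the claim and (F3), the series $\sum h_n$ converges unconditionally. The set of all sums $\sum\alpha_nh_n$ with $\alpha_n\in\{-1,0,1\}$ is therefore compact, and has an admissible number $r$. This number is admissible for every $K_n$. Thus $r_n\ge r$ for all $n$, a contradiction. ∎

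## 5. A Smooth Lattice That Is Not UMD

Fix an integer $k\ge2$ and a real number $q>k$. Choose $a$ and $s$ with
$$k<s<a<q\qquad\text{and}\qquad s<k+1.$$
Let $E_n$ be the spaces of (F4). Each is $\mathbb R^{4^n}$ with a norm obtained by alternately taking $\ell_q$ and $\ell_a$ norms of pairs. Put
$$Y:=\Big(\bigoplus_{n\ge1}E_n\Big)_{\ell_a}.$$

**Theorem 5.1.** *The function $\Phi(x)=\|x\|^a$ is of class $C^k$ on $Y$.*

The norm of $E_n$ has $2n$ layers, and estimating its derivatives one layer at a time gives constants that grow with $n$. The next proposition gives uniform constants. In this section, $C$ denotes constants that depend only on $k,s,a,q$, and $\Phi_n$ denotes the $a$-th power of the norm of $E_n$.

**Proposition 5.2.** *If $x\in E_n$ has no zero coordinate, then for all $h\in E_n$ and $0\le j\le k$,*
$$\big|D^j\Phi_n(x)[h^j]\big|\le C\|x\|^{a-j}\|h\|^j,\tag{5.1}$$
$$\Big|\Phi_n(x+h)-\sum_{j=0}^k\frac1{j!}D^j\Phi_n(x)[h^j]\Big|\le C\big(\|x\|^{a-s}\|h\|^s+\|h\|^a\big).\tag{5.2}$$

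### 5.1. Proof of Proposition 5.2

We use two properties of $\Phi_n$ that do not deteriorate with $n$. Let
$$S=\{z\in\mathbb C\setminus\{0\}:|\arg z|<\pi/(2q)\}.$$

**Lemma 5.3.** *(i) The restriction of $\Phi_n$ to the positive orthant extends holomorphically to $S^{4^n}$, and $|\Phi_n(z)|\le\Phi_n((|z_i|)_i)$.*

*(ii) If $x,y,z\in E_n$ satisfy $\big||x_i|^a-|y_i|^a\big|\le|z_i|^a$ for all $i$, then $|\Phi_n(x)-\Phi_n(y)|\le\Phi_n(z)$.*

*Proof.* For $r\in\{a,q\}$, the principal power $z^r$ maps $S$ onto a convex sector that does not contain 0. Hence $(z,w)\mapsto(z^r+w^r)^{1/r}$ maps $S^2$ holomorphically into $S$. Its modulus is at most $(|z|^r+|w|^r)^{1/r}$. Composing these maps gives (i).

For (ii), note that $\Phi_n(x)$ is the norm of the vector $(|x_i|^a)_i$ in the iterated $\ell_1(\ell_{q/a})$ space. The assertion follows from the triangle inequality for this lattice norm. ∎

We also need the two-constants theorem in the following form.

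**Lemma 5.4.** *Let $0<\theta<1$ and $\gamma=\tan(\pi(1-\theta)/4)$. Suppose that $g$ is holomorphic near the disk $|t|\le R$, that $|g|\le M$ on this disk, and that $|g|\le M\epsilon$ on $[-R,R]$, where $0<\epsilon\le1$. Then $|g(t)|\le M\epsilon^\theta$ for $|t|\le\gamma R$.*

*Proof.* We may take $R=1$. In the upper half-disk, the harmonic measure of the diameter is
$$\omega(t)=1-\frac2\pi\arg\frac{1+t}{1-t}\ge1-\frac4\pi\arctan|t|.$$
The maximum principle gives $|g(t)|\le M\epsilon^{\omega(t)}$. The lower half-disk is treated in the same way. ∎

*Proof of Proposition 5.2.* By homogeneity, it suffices to take $\|x\|=\|h\|=1$ and to study $u(t)=\Phi_n(x+th)$. Let $Ju$ denote its Taylor polynomial of degree $k$ at 0. We must show that the coefficients of $Ju$ are bounded by $C$, and that
$$|u(t)-Ju(t)|\le C(|t|^s+|t|^a)\qquad\forall t\in\mathbb R.\tag{5.3}$$

**Truncating the direction.** For $l\ge0$, let $h^{(l)}$ agree with $h$ in the coordinates where $|h_i|\le2^l|x_i|$, and vanish in the others. Put $u_l(t)=\Phi_n(x+th^{(l)})$. Since $x$ has no zero coordinate, $u_l=u$ for all large $l$.

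Let $c=\sin(\pi/(4q))$. For complex $|t|\le c2^{-l}$, the number $|x_i|(1+th_i^{(l)}/x_i)$ lies in $S$ and has modulus at most $2|x_i|$. For real $t$ in this range it equals $|x_i+th_i^{(l)}|$. By Lemma 5.3(i), $u_l$ extends holomorphically near this disk, and $|u_l|\le2^a$ on it.

Now let $t$ be real with $|t|\le2^{-l}$. In a coordinate where $x+th$ and $x+th^{(l)}$ differ, both entries have modulus at most $2^{1-l}|h_i|$. Lemma 5.3(ii) gives
$$|u(t)-u_l(t)|\le2^a\,2^{-la}.\tag{5.4}$$

**Estimating each scale.** Put $g_0=u_0$ and $g_l=u_l-u_{l-1}$ for $l\ge1$, and let $M=2^{2a+1}$. On the disk $|t|\le c2^{-l}$ we have $|g_l|\le M$. On its real diameter we have $|g_l|\le M2^{-la}$, by (5.4) when $l\ge1$. Lemma 5.4 with $\theta=s/a$ yields
$$|g_l(t)|\le M2^{-ls}\qquad\text{for }|t|\le R_l:=\gamma c2^{-l}.$$
By Cauchy's estimates, the coefficient of $t^j$ in $g_l$ has modulus at most
$$M2^{-ls}R_l^{-j}\qquad(j\ge0).\tag{5.5}$$

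**Summing the scales.** We have $Ju=\sum_lJg_l$, where only finitely many terms are nonzero. For $j\le k<s$, the bounds (5.5) are summable in $l$. This bounds the coefficients of $Ju$. It also proves (5.3) for $|t|>R_1$, because $|u(t)|\le(1+|t|)^a$ and $k<a$.

If $0<|t|\le R_1$, choose $L\ge0$ with $R_{L+2}<|t|\le R_{L+1}$, and write
$$u-Ju=(u-u_L)+\sum_{l\le L}(g_l-Jg_l)-\sum_{l>L}Jg_l.$$
For $l\le L$ we have $|t|\le R_l/2$, so the tail of the Taylor series of $g_l$ is dominated by a geometric series. From (5.4) and (5.5) we obtain
$$|u(t)-Ju(t)|\le C2^{-La}+C\sum_{l\le L}2^{-ls}2^{(l-L)(k+1)}+C\sum_{l>L}2^{-ls}2^{(l-L)k}.$$
Since $s<a$ and $k<s<k+1$, each of the three terms is at most $C2^{-Ls}\le C|t|^s$. This proves (5.3). ∎

### 5.2. Proof of Theorem 5.1

What remains is a standard converse to Taylor's theorem; compare [12, Chapter 1]. Let $Y_0$ be the dense set of vectors $x=(x_n)\in Y$ with no zero coordinate. For $x\in Y_0$ and $0\le j\le k$, put
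$$A_j(x)[h^j]=\sum_nD^j\Phi_n(x_n)[h_n^j],\qquad\Pi_x(h)=\sum_{j=0}^k\frac1{j!}A_j(x)[h^j].$$
By (5.1), polarization and Hölder's inequality, $A_j(x)$ defines a symmetric $j$-linear form on $Y$ of norm at most $C\|x\|^{a-j}$. Summing (5.2) over $n$ and using Hölder's inequality again, we get
$$|\Phi(x+h)-\Pi_x(h)|\le C\big(\|x\|^{a-s}\|h\|^s+\|h\|^a\big).$$

Fix $R>0$. Let $x\ne y$ be points of $Y_0$ of norm less than $R$, and put $\tau=\|x-y\|$. For $\|z\|\le\tau$, both $\Pi_y(z)$ and $\Pi_x(y-x+z)$ are within $C_R\tau^s$ of $\Phi(y+z)$.

A polynomial of degree at most $k$ that is bounded by $M$ on a ball of radius $\tau$ has $j$-th derivative of norm at most $CM\tau^{-j}$ at the center. This follows by restricting to lines and polarizing. Applying it to $z\mapsto\Pi_y(z)-\Pi_x(y-x+z)$ gives
$$\Big\|A_j(y)-\sum_{i=j}^k\frac1{(i-j)!}A_i(x)\big[(y-x)^{i-j},\,\cdot\,\big]\Big\|\le C_R\|x-y\|^{s-j}.\tag{5.6}$$

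Each $A_j$ is therefore uniformly continuous on bounded subsets of $Y_0$. It extends continuously to $Y$, and (5.6) persists for the extensions. For $j<k$ we have $s-j>1$, so (5.6) shows that $A_j$ is Fréchet differentiable with derivative $A_{j+1}$. Since $A_0=\Phi$ and $A_k$ is continuous, $\Phi$ is of class $C^k$. ∎

## 6. Proof of the Main Theorems

**The first assertion of Theorem 1.2.** A space of cotype $q\le k$ has cotype $k$. If it is $C^k$-smooth, it has a separating polynomial by Theorem 4.1. It is then UMD by Theorem 3.1.

**The second assertion of Theorem 1.2.** Take the lattice $Y$ of Section 5. It contains every $E_n$ isometrically, so it is not UMD by (F4). By Theorem 5.1, its norm $\Phi^{1/a}$ is of class $C^k$ away from the origin. Composing $\Phi$ with a smooth cutoff gives a $C^k$ bump.

It remains to check the cotype. All exponents in the definition of $Y$ are at most $q$. Minkowski's inequality, applied at each layer, therefore gives the first of the inequalities
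$$\Big(\sum_j\|y_j\|^q\Big)^{1/q}\le\Big\|\Big(\sum_j|y_j|^q\Big)^{1/q}\Big\|\le\Big\|\Big(\sum_j|y_j|^2\Big)^{1/2}\Big\|\le\sqrt2\;\mathbb E\Big\|\sum_j\epsilon_jy_j\Big\|.$$
The second holds because $q\ge2$. The third follows from Khintchine's inequality in each coordinate and Jensen's inequality. Thus $Y$ has cotype $q$. ∎

**Theorem 1.1.** A UMD space is reflexive, so it does not contain $c_0$. Conversely, let $X$ be a $C^\infty$-smooth space not containing $c_0$. By (F2) it is superreflexive, and so it has cotype $k$ for some integer $k\ge2$. The first assertion of Theorem 1.2 shows that it is UMD. ∎

## 7. Remarks on Gowers Norms and Other Examples

Theorem 3.2 applies, with constants independent of the dimension, to the following norms. In each case $m\ge4$ is even.

* **Graph norms.** For a graph with $m$ edges, take $\big(\int\prod_{ij}f(x_i,x_j)\big)^{1/m}$, with the product over the edges, whenever this is a norm. Hatami [14] determined the moduli of convexity and smoothness of these norms.
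* **Norms from hyperbolic polynomials.** If $\lambda_i(x)$ are the eigenvalues of $x$ with respect to a complete hyperbolic polynomial, then $(\sum_i\lambda_i(x)^m)^{1/m}$ is a norm [1]. Its $m$-th power is a form by Newton's identities.
* **Gowers norms** [11]. Let $d\ge2$ and $m=2^d$, and let $\mathcal C$ denote complex conjugation. For finitely supported $f:\mathbb Z^n\to\mathbb C$,
$$\|f\|_{U^d}^m=\sum_{x,h_1,\dots,h_d\in\mathbb Z^n}\ \prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}f(x+\omega_1h_1+\dots+\omega_dh_d).$$
This is a form of degree $m$ over the reals.

In the last example, Theorem 3.1 shows that sharp cutoffs are bounded. Expanding the cutoff in a Fourier series and using the triangle inequality would lose a factor that grows with the support of $f$.

**Corollary 7.1.** *Let $d\ge2$ and $m=2^d$, and let $\varphi$ be a real polynomial on $\mathbb Z^n$ of degree at most $d-1$. Every finitely supported $f:\mathbb Z^n\to\mathbb C$ satisfies*
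$$\|\mathbf 1_{\{\varphi\ge0\}}f\|_{U^d}\le6\,m\log m\;\|f\|_{U^d}.$$

*Proof.* Add a small positive constant to $\varphi$, approximate its coefficients by rationals, and clear denominators. This gives a polynomial $\psi$ of degree at most $d-1$ with integer coefficients. On the finite support of $f$, it is positive where $\varphi\ge0$ and negative elsewhere.

Regard the complex functions supported in the support of $f$ as a real Banach space under the $U^d$ norm. Then $u(\theta)=e^{i\theta\psi}f$ is a trigonometric polynomial of mean zero with values in this space, and
$$Hu(\theta)=-ie^{i\theta\psi}\operatorname{sgn}(\psi)f.$$
Multiplication by $e^{i\theta\psi}$ preserves the $U^d$ norm, because the $d$-th differences of $\psi$ vanish. Theorem 3.1 with $\kappa=1$ therefore gives
$$\|\operatorname{sgn}(\psi)f\|_{U^d}\le4e\,m\log m\,\|f\|_{U^d}.$$
Finally, $\mathbf 1_{\{\varphi\ge0\}}f=\frac12(f+\operatorname{sgn}(\psi)f)$, and $\frac12+2e\,m\log m\le6\,m\log m$. ∎

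## Appendix A. Proof of Lemma 3.3

We may assume that $G\ne0$. For real $x$ and $y$, the Poisson inequality states that
$$\log|G(x+iy)|\le\frac1\pi\int_{\mathbb R}\frac{\log|G(x+yt)|}{1+t^2}\,dt.$$
It suffices to check this for a linear factor $z-\zeta$ and $y>0$. The right-hand side then equals $\log|x+iy-\zeta^*|$, where $\zeta^*$ is whichever of $\zeta,\bar\zeta$ lies in the closed lower half-plane. This is at least $\log|x+iy-\zeta|$.

If $|x+iy|\le\rho$, then $1+|x+yt|\le(1+\rho)(1+\rho|t|)$. Consequently,
$$\log|G(x+iy)|\le m\rho+\frac{2m}\pi\int_0^\infty\frac{\log(1+\rho t)}{1+t^2}\,dt.$$
Splitting at $t=1/\rho$, we bound the integral by
$$\rho\int_0^{1/\rho}\frac{t\,dt}{1+t^2}+\rho\int_1^\infty\frac{\log(1+v)}{v^2}\,dv=\rho\Big(\tfrac12\log(1+\rho^{-2})+2\log2\Big)\le\rho\Big(\log\tfrac1\rho+\tfrac52\log2\Big).$$

Put $L=\log m$. Since $m\ge4$, we have $1\le L$, $\frac52\log2\le\frac54L$, and $\log(1/\rho)=\log4+L+\log L\le3L$. As $m\rho=1/(4L)$, we conclude that
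$$\log|G(x+iy)|\le\frac14\Big(1+\frac2\pi\cdot\frac{17}4\Big)<1.\qquad∎$$
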